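\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\title{On the growth of canonical stability indices of varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
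\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $r_n$ be the least integer such that $|mK_X|$ is birational for all $m\geq r_n$ and all smooth projective $n$-folds $X$ of general type. The sequence $\{r_n\}$ is conjectured to be strictly increasing. We prove this, in the stronger form $r_n>r_{n-1}^{1.04}$, for at least one tenth of all dimensions. The proof rests on the inequality $r_n\leq n^{Cn}(r_1\cdots r_{n-1})^2$, where $C$ is an absolute constant. For varieties of positive geometric genus the square can be removed.
\end{abstract}
\maketitle

\section{Introduction}

All varieties are defined over $\bC$.

The \emph{canonical stability index} $r_s(X)$ of a smooth projective variety $X$ of general type is the least positive integer $l$ such that $|mK_X|$ defines a birational map for every $m\geq l$. Let $r_n$ be the supremum of $r_s(X)$ in dimension $n$, and let $r_n^+$ be the supremum over those $X$ with $p_g(X)>0$. These numbers are finite by the theorem of Hacon--McKernan \cite{HM06}, Takayama \cite{Tak06} and Tsuji \cite{Tsu06}. Its proof gives no value for them, and finding one is \cite[Problem 1.5]{HM06}.

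Few terms are known. One has $r_1=3$, $r_2=5$ \cite{Bom73} and $27\leq r_3\leq 57$ (see \cite{C18}), and Yu \cite{Yu26} has recently obtained $r_3^+=14$. The examples of Esser--Totaro--Wang \cite{ETW23} show that both sequences grow at least doubly exponentially.

This paper concerns the relation between consecutive terms. Products with a curve give $r_n\geq r_{n-1}$. The lifting principle of Chen and Liu \cite{CL23} says that $n$-folds of sufficiently large volume satisfy $r_s(X)\leq r_{n-1}$. It leaves open whether any $n$-fold exceeds this bound. Lacini conjectured that $r_n>r_{n-1}$ for all $n$ \cite[Conjecture 1.4]{Lac23}. Chen and Liu point out that the inequality $r_n\geq nr_{n-1}+2$, together with Lacini's results, would already imply the lifting principle.

We establish a much stronger inequality in a positive proportion of dimensions.

\begin{thm}\label{main}
For every sufficiently large integer $m$:
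\begin{itemize}
\item[(1)] at least $m/10$ of the integers $n\leq m$ satisfy $r_n>r_{n-1}^{1.04}$;
\item[(2)] at least $m/7$ of the integers $n\leq m$ satisfy $r^+_n>(r^+_{n-1})^{1.04}$.
\end{itemize}
In particular, the set of $n$ with $r_n\geq nr_{n-1}+2$ has lower density at least $1/10$.
\end{thm}

This falls short of Lacini's conjecture, which remains open. The proof counts the good dimensions and does not identify them.

Lower bounds alone cannot give Theorem \ref{main}, since a rapidly growing sequence may be constant apart from rare and enormous jumps. The next theorem excludes such jumps.

\begin{thm}\label{rec}
There is an effectively computable absolute constant $C$ such that, for all $n\geq 2$,
$$r_n\leq n^{Cn}\,(r_1r_2\cdots r_{n-1})^2\qquad\text{and}\qquad r_n^+\leq n^{Cn}\,r_1^+r_2^+\cdots r_{n-1}^+ .$$
\end{thm}

\begin{cor}\label{cor}
There is an effectively computable absolute constant $C$ such that $r_n\leq 2^{C3^n}$ and $r_n^+\leq 2^{C2^n}$ for all $n$.
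\end{cor}

The main tool is the following bound for the poles of a function in terms of the zeros of a top form. Its point is that the bound does not involve $m$. For a $\bQ$-divisor $A$ on a normal variety, we write $H^0(A)$ for the space of rational functions $h$ with $h=0$ or $\Div h+A\geq 0$.

\begin{thm}\label{key}
Let $W$ be a normal projective variety of dimension $n\geq 2$, and let $A$ be an effective ample $\bQ$-Cartier $\bQ$-divisor on $W$. Assume that
\begin{itemize}
\item[(1)] $K_W+\Theta\sim_\bQ A$ for some effective $\bQ$-divisor $\Theta$;
\item[(2)] $H^0(A)$ contains $n$ algebraically independent functions.
\end{itemize}
Put $b=(2n+5)^{n-1}A^n$. Let $\omega\neq0$ be a rational $n$-form and let $0\neq h\in H^0(A)$. If $h\,\omega^{m}$ is a holomorphic pluricanonical form on a resolution of $W$ for some $m\geq 1$, then on $W$
$$(\text{divisor of poles of }h)\ \leq\ 8b\log_2(2b)\cdot(\text{divisor of zeros of }\omega).$$
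\end{thm}

Here is the plan of the proof of Theorem \ref{rec}. We work on the projective cone $Y$ over the canonical model of $X$, and consider the successive minima of its polarization in the sense of Ambro--Ito \cite{AI20}. The last minimum is the Seshadri constant of $Y$, and we show that it controls $r_s(X)$ up to a polynomial factor (Proposition \ref{cone}). As in the work of Hwang--Keum \cite{HK03} and Nakamaye \cite{Nak05}, a gap between two minima produces a special subvariety through a very general point. When that subvariety has dimension $k<n$, adjunction bounds the gap in terms of $r_k$. Only the first gap escapes this induction. It produces a divisor $W$ of the cone which carries a tautological $n$-form, and Theorem \ref{key} applies to $W$.

Theorem \ref{key} is proved by realizing a log canonical threshold as a monodromy exponent. Bounding such a denominator by a Betti number, through Euler's function, is the method of Fujino--Mori \cite{FM00}. We bound the relevant Betti number linearly in a volume, using Bernstein's multiplicity of a holonomic module \cite{Ber72}. Among recent works, those on Calabi--Yau varieties by OpenAI \cite{OAI26} and Hu--Liu--Shen \cite{HLS26} are closest in method. In particular, \cite{HLS26} combines gaps for Seshadri constants with the Hodge structure generated by a top form.

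\section{Preliminary}

We use the following standard facts. A subvariety through a very general point of a variety $X$ of general type is of general type, and it has $p_g>0$ if $p_g(X)>0$. Here $r_s$ and $p_g$ of a singular variety are those of a resolution. The sequences $\{r_n\}$ and $\{r_n^+\}$ are nondecreasing.

\subsection{Seshadri constants.}
Let $L$ be an ample $\bQ$-Cartier $\bQ$-divisor on a projective variety $Y$. At a smooth point $y$, put $\eps(L,y)=\inf (L\cdot\Gamma)/\mult_y\Gamma$, where $\Gamma$ runs over the curves through $y$. We write $\eps(L)$ for the value at a very general point. Then $\eps(L,y)\leq\eps(L)$ for every smooth point $y$, and $L^{\dim Y}\geq\eps(L)^{\dim Y}$ (see \cite[Section 5.1]{Laz04}).

\begin{lemma}\label{sesh}
Assume that $Y$ is normal of dimension $N$.
\begin{itemize}
\item[(1)] If $0\leq A\sim_\bQ aL$ and $H^0(A)$ contains $N$ algebraically independent functions, then $\eps(L)\geq 1/a$.
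\item[(2)] If $L$ is an integral Weil divisor and $c>2N/\eps(L)$ is an integer, then $|K_Y+cL|$ is birational.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $h_1,\dots,h_N$ be the functions. At a general point $y$, the $h_i-h_i(y)$ are local coordinates. Hence a curve $\Gamma\ni y$ is not contained in one of the effective divisors $\Div(h_i-h_i(y))+A$. This gives $aL\cdot\Gamma\geq\mult_y\Gamma$.

(2) Take a log resolution of $Y$ and blow up two very general points, with exceptional divisors $E_1,E_2$. Let $\mu$ be the composite morphism. Each $c\mu^*L-2NE_i$ is nef and big, so their average $c\mu^*L-N(E_1+E_2)$ is too. By Kawamata--Viehweg vanishing, $K+\lceil c\mu^*L\rceil$ separates the two points on the resolution. Now push forward to $Y$.
\end{proof}

In particular, a canonical model $X$ of dimension $n$ satisfies
\begin{equation}\label{rs}
r_s(X)\leq \frac{2n}{\eps(K_X)}+2 .
\end{equation}

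\subsection{Successive minima.}
Let $Y$ be normal and projective of dimension $N$, let $L$ be ample, and let $x\in Y$ be very general. For $t\geq0$, let $B_t$ be the intersection of the supports of all effective $\bQ$-divisors $D\sim_\bQ L$ with $\mult_xD>t$. If there is no such divisor, put $B_t=Y$. The \emph{successive minima} of $L$ are
$$\eps_i=\inf\{t\geq0\mid \operatorname{codim}_x B_t<i\},\qquad 1\leq i\leq N .$$

\begin{thm}\label{AI}
With this notation, the following statements hold.
\begin{itemize}
\item[(1)] {\rm(Ambro--Ito \cite{AI20})} One has $\eps_1\geq\dots\geq\eps_N=\eps(L)$ and $L^N\leq N!\,\eps_1\cdots\eps_N$.
\item[(2)] {\rm(Differentiation lemma; \cite{EKL95}, \cite{Nak05}, \cite{AI20})} Let $s<t$, and let $Z\ni x$ be an irreducible component of $B_s$. Every effective $D\sim_\bQ L$ with $\mult_xD>t$ has $\mult_ZD\geq t-s$.
\end{itemize}
\end{thm}

\begin{defi}
{\em Let $\delta>0$. A subvariety $Z\subset Y$ meeting the smooth locus is \emph{$\delta$-cut out by $L$} if there are finitely many effective $\bQ$-divisors $D_j\sim_\bQ L$, each with $\mult_ZD_j\geq\delta$, such that $Z$ is an irreducible component of $\bigcap_j\Supp D_j$.}
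\end{defi}

\begin{lemma}\label{gap}
Let $1\leq i<N$ and $\eps(L)<\delta<\eps_i-\eps_{i+1}$. Then $x$ lies on a subvariety $Z$ of codimension $i$ which is $\delta$-cut out by $L$ and satisfies $\eps(L|_Z)\leq\eps(L)$.
\end{lemma}

\begin{proof}
Choose $\eps_{i+1}<s<t<\eps_i$ with $t-s\geq\delta$. The sets $B_s\subset B_t$ both have codimension $i$ at $x$. So they share a component $Z\ni x$ of codimension $i$. By Theorem \ref{AI}(2), any finite collection of divisors $D_j$ defining $B_t$ shows that $Z$ is $\delta$-cut out.

Let $y\in Z$ be very general, and let $\eps(L)<e<\delta$. There is a curve $\Gamma\subset Y$ through $y$ with $L\cdot\Gamma<e\mult_y\Gamma$. Since $\mult_yD_j\geq\delta$, this curve lies in every $D_j$, and hence in $Z$. Thus $\eps(L|_Z)\leq e$. Let $e$ tend to $\eps(L)$.
\end{proof}

\subsection{Adjunction.}\label{adjunction}
Let $Y$ be normal and projective, and let $\Delta\geq0$ be a $\bQ$-divisor such that $K_Y+\Delta$ is $\bQ$-Cartier. Let $W$ be the normalization of a subvariety $Z\subset Y$. We need two forms of adjunction.
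\begin{itemize}
\item[(i)] If $Z$ is a divisor of coefficient $1$ in $\Delta$, then $(K_Y+\Delta)|_W\sim_\bQ K_W+\Theta$, where the different $\Theta$ is effective \cite[Section 4.1]{Kol13}.
\item[(ii)] Suppose that, near the generic point of $Z$, the pair $(Y,\Delta)$ is lc with a unique lc place, whose center is $Z$. Then, for any ample $\bQ$-divisor $H$, one has $(K_Y+\Delta+H)|_W\sim_\bQ K_W+\Theta$ with $\Theta\geq0$. This is Kawamata's subadjunction \cite[Theorem 8.6.1]{Kol07}.
\end{itemize}

\begin{lemma}\label{adj}
Assume that $K_Y\sim_\bQ aL$ with $a\geq0$ and $L$ ample. Let $Z$ be a subvariety of positive dimension and of general type which is $\delta$-cut out by $L$. Then
$$r_s(Z)\Bigl(a+\frac{\dim Y}{\delta}\Bigr)\,\eps(L|_Z)\geq1 .$$
\end{lemma}

\begin{proof}
For divisible $k$, consider the linear system spanned by the $kD_j$. Let $D\sim_\bQ L$ be $1/k$ times an average of many general members. Near the generic point of $Z$, the base locus of the system is $Z$. The lc threshold $t$ of $D$ at that point is at most $\dim Y/\delta$, and $Z$ is the only lc center of $(Y,tD)$ there.

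Fix a rational number $a'>a+\dim Y/\delta$. By the usual tie breaking with a small multiple of $L$, and by (ii), we get $K_W+\Theta\sim_\bQ a'L|_W$ with $\Theta\geq0$. Put $m=r_s(Z)$, and take a nonzero holomorphic $m$-canonical form $\sigma$ on a resolution of $W$. Then Lemma \ref{sesh}(1) applies to $\Div_W\sigma+m\Theta\sim_\bQ ma'L|_W$. It gives $ma'\eps(L|_Z)\geq1$.
\end{proof}

\subsection{The canonical cone.}\label{conesec}
Let $X$ be a canonical model of dimension $n\geq2$. Write $R=\bigoplus R_m$ for its canonical ring and $R_{\leq c}=\bigoplus_{m\leq c}R_m$. Put
$$Y=\operatorname{Proj}R[z],\qquad \deg z=1,\qquad L=\{z=0\}.$$
Then $Y$ is normal of dimension $n+1$, with function field $\bF=\operatorname{Frac}R$. The prime divisor $L$ is $\bQ$-Cartier and ample, and
$$H^0(cL)=R_{\leq c},\qquad L^{n+1}=\vol(X).$$
Let $o\in Y$ be the vertex and $\pi:Y\setminus\{o\}\to X$ the projection. A general ruling has $L$-degree $1$, so $\eps(L)\leq1$.

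Let $\eta$ be a local generator of $\omega_X$ on the smooth locus of $X$. Write $y$ for $\eta$ regarded as an element of degree one of $\bF$. Then $1/y$ is a fiber coordinate of the line bundle $\pi$. The \emph{tautological form}
$$\theta=y^{-1}\pi^*\eta$$
does not depend on $\eta$. The $(n+1)$-form $d\theta$ has no zeros or poles in codimension one, so $K_Y\sim0$. For $s\in R_m$ we have
\begin{equation}\label{taut}
s\cdot\theta^m=\pi^*s ,
\end{equation}
where $s$ is a function on the left and a pluricanonical form on the right.

For $s_i\in R_{m_i}$, define $J(s_0,\dots,s_n)$ by
$$ds_0\wedge\dots\wedge ds_n=J(s_0,\dots,s_n)\,d\theta .$$
If $\eta=dx_1\wedge\dots\wedge dx_n$ and $s_i=a_i(x)y^{m_i}$, then $J=-\det(m_ia_i,\partial a_i/\partial x_j)\,y^{1+\sum m_i}$. Hence
\begin{equation}\label{jac}
J(s_0,\dots,s_n)\in R_{1+m_0+\dots+m_n}.
\end{equation}

The Seshadri constant of a cone can be far larger than that of its base, as weighted projective spaces show. This does not happen for canonical cones.

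\begin{prop}\label{cone}
One has $\eps(K_X)\geq \eps(L)/(2(n+1)^4)$.
\end{prop}

\begin{proof}
Put $c=\lfloor2(n+1)/\eps(L)\rfloor+1$, so that $c\leq(2n+3)/\eps(L)$. By Lemma \ref{sesh}(2), the space $R_{\leq c}$ generates $\bF$. Choose algebraically independent homogeneous elements $f_0,\dots,f_n\in R_{\leq c}$.

\medskip
\emph{Step 1.} A subfield containing the logarithmic derivatives.

Let $\bK_m$ be the algebraic closure in $\bF$ of the field generated by the ratios $s/s'$, where $s,s'\in R_j$ and $j\leq m$. It is contained in $\bC(X)$. Put $w=(n+1)c+1$. Comparing transcendence degrees in the chain $\bK_c\subset\bK_{c+w}\subset\dots\subset\bK_{c+(n+1)w}$, we find $m$ such that
$$c\leq m\leq c+nw\leq(n+1)^2c\qquad\text{and}\qquad \bK:=\bK_m=\bK_{m+w}.$$
Let $s\neq0$ be homogeneous of degree at most $m$. Cramer's rule gives
$$\frac{ds}{s}=\sum_i\lambda_i\frac{df_i}{f_i},\qquad
\lambda_i=\frac{f_i\,J(f_0,\dots,f_{i-1},s,f_{i+1},\dots,f_n)}{s\,J(f_0,\dots,f_n)} .$$
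By \eqref{jac}, the numerator and the denominator lie in the same $R_j$ with $j\leq m+w$. Hence $\lambda_i\in\bK$.

So the $(n+1)$-dimensional $\bK$-space $V=\bigoplus\bK\,df_i/f_i$ contains all these forms $ds/s$. It therefore contains the differentials of a transcendence basis of $\bK$, chosen among the ratios $s/s'$. Put $k=\operatorname{trdeg}(\bF/\bK)$. It follows that the image of $V$ in $\Omega_{\bF/\bK}$ has $\bK$-dimension at most $k$.

\medskip
\emph{Step 2.} The equality $\bK=\bC(X)$.

Let $G\subset\bF^*/\bK^*$ be generated by a homogeneous basis of $R_{\leq c}$. Since $\bK$ is algebraically closed in $\bF$, the group $G$ is free. Choose a basis of $G$ represented by homogeneous elements $t_1,\dots,t_l\in\bF$, with $\deg t_j=0$ for $j<l$.

The divisors of the $t_j$ on a normal projective model of $\bF/\bK$ are linearly independent. Taking residues, as in the classical argument of Ax and Rosenlicht (see \cite{Ros76}), we see that the forms $dt_j/t_j\in\Omega_{\bF/\bK}$ are linearly independent over $\bK$. By Step 1, $l\leq k$.

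On the other hand, $\bF=\bK(t_1,\dots,t_l)$. So $l=k$ and the $t_j$ are algebraically independent over $\bK$. The subfield $\bK(t_1,\dots,t_{k-1})\subset\bC(X)$ has transcendence degree $n$ over $\bC$ and is algebraically closed in $\bF$. Hence it equals $\bC(X)$. As $X$ is not ruled, $k=1$ and $\bK=\bC(X)$.

\medskip
\emph{Step 3.} Conclusion.

By Step 2, there are $n$ algebraically independent ratios $s_i/s_i'$ with $\deg s_i=\deg s_i'\leq m$. Apply Lemma \ref{sesh}(1) to $\sum_i\Div s_i'$. This gives
$$\frac1{\eps(K_X)}\leq nm\leq \frac{n(n+1)^2(2n+3)}{\eps(L)}\leq\frac{2(n+1)^4}{\eps(L)} .\qedhere$$
\end{proof}

\subsection{Holonomic modules and periods.}
Let $\cM$ be a module over the Weyl algebra $A_d=\bC\langle x_1,\dots,x_d,\partial_1,\dots,\partial_d\rangle$. Suppose that $\cM=\bigcup_k\cM_k$ is an increasing filtration, that each $x_i$ and $\partial_i$ maps $\cM_k$ into $\cM_{k+1}$, and that
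$$\dim\cM_k\leq v\,k^d/d!+o(k^d).$$
Then Bernstein's theorem says that $\cM$ is holonomic, of multiplicity $e(\cM)\leq v$ (\cite{Ber72}, \cite[Chapter 1]{Bj79}). The next lemma is the standard proof of finiteness of de Rham cohomology, with the multiplicity kept in view.

\begin{lemma}\label{bern}
If $\cM$ is holonomic, then $\dim_\bC\bigl(\cM/\sum_i\partial_i\cM\bigr)\leq e(\cM)$.
\end{lemma}

\begin{proof}
The elements killed by a power of $\partial_d$ form a submodule, on which $\partial_d$ is surjective by Kashiwara's lemma. Dividing by it does not change $\cM/\partial_d\cM$ and does not increase the multiplicity. So we may assume that $\partial_d$ is injective.

For a good filtration, the image of $\cM_k$ in $\cM/\partial_d\cM$ then has dimension at most
$$\dim\cM_k-\dim\cM_{k-1}=e(\cM)\frac{k^{d-1}}{(d-1)!}+o(k^{d-1}).$$
Thus $\cM/\partial_d\cM$ is holonomic over $A_{d-1}$, of multiplicity at most $e(\cM)$. Conclude by induction on $d$.
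\end{proof}

\begin{lemma}\label{periods}
Let $F$ be a smooth projective variety of dimension $d\geq1$. Let $g:F\to\bP^d$ be a generically finite morphism and $M$ the pullback of a hyperplane. For every holomorphic $d$-form $\xi$ on $F$,
$$\dim_\bQ\Bigl\{\int_\gamma\xi\ \Bigm|\ \gamma\in H_d(F,\bQ)\Bigr\}\leq\vol\bigl(2K_F+(2d+3)M\bigr).$$
\end{lemma}

\begin{proof}
Let $\bA^d$ be the complement of the hyperplane, and let $\bar F$ be the normalization of $\bP^d$ in $\bC(F)$. Let $U\subset\bar F$ be the locus of points over $\bA^d$ at which $\bar F\to\bP^d$ is \'etale. For a morphism from a normal variety to a smooth one, the inclusion of the \'etale locus is an affine morphism \cite{Stacks}. Hence $U$ is smooth and affine.

Both sides of the inequality are unchanged by passing to a higher smooth model. So we may assume that $F\to\bar F$ is an isomorphism over $U$. Let $P\sim K_F+(d+1)M$ be the ramification divisor of $g$, and put $D=2P+M$. Then $F\setminus U=\Supp D$, and so
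$$\OO(U)=\bigcup_kH^0(kD).$$

The coordinates $x_i$ of $\bA^d$ and the lifted vector fields $\partial_i$ make $\OO(U)$ an $A_d$-module. The poles of $x_i$ are bounded by $M$. The field $\partial_i$ is regular on $\bP^d$, so its lift has poles bounded by $P$. Therefore $\partial_i$ increases the poles of a function in $H^0(kD)$ by at most $P+D_{\rm red}\leq D$. By Bernstein's theorem, $e(\OO(U))\leq\vol(D)$. By Grothendieck's algebraic de Rham theorem and Lemma \ref{bern},
$$\dim H^d(U,\bC)=\dim\Bigl(\OO(U)\big/\sum_i\partial_i\OO(U)\Bigr)\leq\vol(D).$$

Finally, consider the exact sequence
$$H_d(\Supp D,\bQ)\to H_d(F,\bQ)\to H_d(F,\Supp D;\bQ)\cong H^d(U,\bQ).$$
Since $\Supp D$ has dimension $d-1$, the form $\xi$ has zero integral over every cycle in it. So the period map factors through a subspace of $H^d(U,\bQ)$.
\end{proof}

\section{A bound for pole orders: the proof of Theorem \ref{key}}

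\begin{proof}[Proof of Theorem \ref{key}]
We may assume that $h$ is not constant. Choose $h_2,\dots,h_n\in H^0(A)$ such that $h,h_2,\dots,h_n$ are algebraically independent.

\medskip
\emph{Step 1.} A threshold.

Take a resolution $\mu:V\to W$ such that
$$t=1/h:V\to\bP^1\qquad\text{and}\qquad g=(1:h_2:\dots:h_n):V\to\bP^{n-1}$$
are morphisms, and such that the components of $\Div\omega$ and $\Div t$ have simple normal crossings. Put
$$\lambda=\min_E\frac{\ord_E\omega+1}{\ord_Et},$$
where $E$ runs over the components of the fiber $t=0$. Since $\omega^m=t\cdot(h\omega^m)$, the form $\omega$ is holomorphic near this fiber and vanishes along each $E$. In particular $\lambda>0$. For small $\rho_0>0$, a computation in local coordinates gives
\begin{equation}\label{int}
\int_{|t|<\rho_0}|t|^{-2s}|\omega|^2<\infty\quad\Longleftrightarrow\quad s<\lambda .
\end{equation}

For $0<|t|<\rho_0$, the fiber $F_t$ is smooth, though possibly disconnected. Write $\omega=\omega_t\wedge dt/t$, where $\omega_t$ is a holomorphic top form on $F_t$. Let $\Lambda$ be the $\bQ$-vector space of period functions
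$$t\longmapsto\int_{\gamma_t}\omega_t$$
on the universal cover of the punctured disc, where $\gamma_t\in H_{n-1}(F_t,\bQ)$ is locally constant.

\medskip
\emph{Step 2.} The inequality $\dim_\bQ\Lambda\leq b$.

The set $\Lambda$ is countable, so evaluation at a very general $t$ is injective on $\Lambda$. Fix such a $t$. Let $F$ be a component of $F_t$, let $F'\subset W$ be its image, and let $F^\nu$ be the normalization of $F'$. Then $F\to F^\nu$ is birational, and $g|_F$ is generically finite.

The prime divisor $F'$ has coefficient $1$ in the effective divisor
$$A_t=\Div(h-1/t)+A\sim_\bQ A,$$
and it is not a component of $\Theta$. Apply Subsection \ref{adjunction}(i) to $(W,\Theta+A_t)$. It shows that $2A|_{F^\nu}-K_{F^\nu}$ is $\bQ$-linearly equivalent to an effective divisor.

Moreover, the pullback $M$ by $g$ of the hyperplane at infinity satisfies $M\leq\mu^*A$. Volumes do not decrease under birational pushforward, so
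$$\vol\bigl(2K_F+(2n+1)M|_F\bigr)\leq(2n+5)^{n-1}A^{n-1}\cdot F' .$$
Apply Lemma \ref{periods} with $d=n-1$, and sum over the components $F$. Since $\sum F'\leq A_t$, we obtain $\dim_\bQ\Lambda\leq(2n+5)^{n-1}A^n=b$.

\medskip
\emph{Step 3.} The order of a monodromy eigenvalue.

The monodromy around $t=0$ acts $\bQ$-linearly on $\Lambda$. Its eigenvalues are roots of unity, by the monodromy theorem. If one of them has order $q$, then the $q$-th cyclotomic polynomial divides the characteristic polynomial. So Euler's function satisfies $\varphi(q)\leq b$.

The elementary bounds $\varphi(q)\geq\sqrt{q/2}$ and $\varphi(q)\geq q/(1+\log_2q)$ give first $q\leq2b^2$, and then
\begin{equation}\label{q}
q\leq2b\log_2(2b).
\end{equation}

\medskip
\emph{Step 4.} The denominator of $\lambda$.

Choose a basis $p_1,\dots,p_l$ of the complex span of $\Lambda$ consisting of generalized eigenfunctions of the monodromy. Let the eigenvalues be $\zeta_j=e^{2\pi i\alpha_j}$, with $\alpha_j\in\bQ$. By the regularity of the Gauss--Manin connection \cite{Del70}, each $p_j$ is $t^{\alpha_j}$ times a polynomial in $\log t$ whose coefficients are meromorphic at $0$.

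By Poincar\'e duality, there are constants $c_{jk}$ such that
$$\int_{F_t}|\omega_t|^2=\sum_{j,k}c_{jk}\,p_j(t)\overline{p_k(t)} .$$
The left side is single valued, and $p_j\overline{p_k}$ is a generalized eigenfunction with eigenvalue $\zeta_j\overline{\zeta_k}$. Hence the terms with $\zeta_j\neq\zeta_k$ add up to zero, and we omit them.

Let $I(\rho)$ be the mean value of this function on the circle $|t|=\rho$. Integrating term by term, we see that $I(\rho)$ is a finite sum of expressions $\rho^{2\alpha_j}(\log\rho)^e\,u(\rho)$, with $u$ meromorphic at $0$. Since $I$ is not identically zero,
$$I(\rho)\sim c\,\rho^{\beta}|\log\rho|^{e}\qquad(\rho\to0)$$
for some $c>0$, some $e\geq0$, and some $\beta\in2\alpha_j+\bZ$. By Fubini's theorem, the integral in \eqref{int} converges exactly when $2s<\beta$. Thus $2\lambda=\beta$.

Let $q$ be the order of $\zeta_j$. Then $2q\lambda$ is an integer. It is positive by Step 1, so $\lambda\geq1/(2q)$.

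\medskip
\emph{Step 5.} Conclusion.

Let $E$ be a prime divisor of $W$ along which $h$ has a pole. By Step 1, $\ord_E\omega\geq1$. Hence
$$-\ord_Eh\leq\frac{\ord_E\omega+1}{\lambda}\leq4q\ord_E\omega .$$
The theorem follows from \eqref{q}.
\end{proof}

\section{The proofs of Theorem \ref{rec}, Corollary \ref{cor} and Theorem \ref{main}}

For $n\geq2$, we write $u\lesssim v$ if $u\leq n^{Cn}v$ for an effectively computable absolute constant $C$. Put
$$\Pi_n=r_1\cdots r_{n-1},\qquad \Pi_n^+=r_1^+\cdots r_{n-1}^+ .$$
We begin with the case of positive geometric genus, where the cone is not needed.

\begin{prop}\label{plus}
One has $r_n^+\lesssim\Pi_n^+\log\Pi_n^+$.
\end{prop}

\begin{proof}
Let $X$ be a canonical model of dimension $n$, with $0\neq\omega\in H^0(X,K_X)$. Put $\eps=\eps(K_X)$, and let $\eps_i$ be the successive minima of $K_X$. By \eqref{rs}, it suffices to bound $1/\eps$. So we may assume that $\eps\, r^+_{n-1}\leq1/2$.

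Suppose that $2n\eps\, r^+_{n-i}<\delta<\eps_i-\eps_{i+1}$ for some $i<n$ and some $\delta$. Lemma \ref{gap} gives a subvariety $Z$ of dimension $n-i$ through a very general point. It is of general type with $p_g>0$. By Lemma \ref{adj},
$$1\leq r^+_{n-i}\Bigl(1+\frac n\delta\Bigr)\eps<\frac12+\frac12,$$
which is absurd. Hence $\eps_i-\eps_{i+1}\leq2n\eps\, r_{n-i}^+$ for all $i<n$. Summing, we get $\eps_i\leq2n^2\eps\, r^+_{n-i}$. By Theorem \ref{AI}(1),
$$\vol(X)\lesssim\eps^n\,\Pi_n^+ .$$

Put $c=\lfloor2n/\eps\rfloor+2$ and $A=c\Div\omega$. The system $|cK_X|$ is birational, and $A^n\lesssim\Pi_n^+$. For every $h\in H^0(A)$, the form $h\omega^c$ is holomorphic on a resolution. So Theorem \ref{key} applies with $W=X$ and $\Theta=(c-1)\Div\omega$. It gives
$$H^0(A)\subset H^0(Q\Div\omega)\quad\text{for an integer } Q\lesssim\Pi_n^+\log\Pi_n^+ .$$
By Lemma \ref{sesh}(1), $1/\eps\leq Q$.
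\end{proof}

\begin{prop}\label{general}
One has $r_n\lesssim\Pi_n^2\log\Pi_n$.
\end{prop}

\begin{proof}
Let $X$ be a canonical model of dimension $n$, and keep the notation of Subsection \ref{conesec}. Put $N=n+1$ and $\eps=\eps(L)$. Let $\eps_1\geq\dots\geq\eps_N=\eps$ be the successive minima of $L$. By Proposition \ref{cone} and \eqref{rs},
\begin{equation}\label{compare}
r_s(X)\lesssim1/\eps\qquad\text{and}\qquad\eps^n\lesssim\vol(X).
\end{equation}
So it suffices to bound $1/\eps$, and we may assume that $\eps\, r_{n-1}\leq1/2$.

Call a subvariety of $Y$ \emph{vertical} if it is a union of rulings. Otherwise call it \emph{horizontal}. A horizontal subvariety is generically finite over its image in $X$.

\medskip
\emph{Step 1.} A large gap comes from a horizontal divisor.

Let $1\leq i\leq n$ and $k=\min\{N-i,\,n-1\}$. Suppose that
$$2N\eps\, r_k<\delta<\eps_i-\eps_{i+1},$$
and let $Z$ be given by Lemma \ref{gap}. We claim that $i=1$ and that $Z$ is horizontal.

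If $Z$ is horizontal and $i\geq2$, then $Z$ is of general type and of dimension $k$. Lemma \ref{adj} with $a=0$ gives $1\leq r_kN\eps/\delta<1/2$, a contradiction.

Suppose that $Z$ is vertical, say the cone over $Z'\subset X$. Then $\dim Z'=n-i\leq k$. Since $\eps(L|_Z)\leq\eps<1$, the variety $Z$ is not a single ruling. Let $\Gamma\subset Z$ be a curve through a very general point $p$ which is not a ruling. Since $R_m\subset H^0(mL)$, we have $K_X\cdot\pi_*\Gamma\leq L\cdot\Gamma$. We also have $\mult_{\pi(p)}\pi_*\Gamma\geq\mult_p\Gamma$. Hence
$$\eps(K_X|_{Z'})\leq\eps .$$

Next, write the divisors which cut out $Z$ in the form $D_j=\frac1l\Div\sigma_j+L$, with $\sigma_j\in R_{\leq l}$. As $Z$ is a cone, each nonzero homogeneous component $\sigma_{j,e}\in R_e$ of $\sigma_j$ vanishes to order at least $\delta l\geq\delta e$ along $Z'$. In particular $e\geq1$. The common zeros of all the $\sigma_{j,e}$ are common zeros of the $\sigma_j$. So the divisors $\frac1e\Div_X\sigma_{j,e}$ show that $Z'$ is $\delta$-cut out by $K_X$. Lemma \ref{adj} on $X$ now gives $1\leq r_k(1+n/\delta)\eps<1$. This contradiction proves the claim.

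\medskip
\emph{Step 2.} A lower bound for the first minimum.

By Step 1, $\eps_i-\eps_{i+1}\leq2N\eps\, r_{N-i}$ for $2\leq i\leq n$. Summing, we get
\begin{equation}\label{minima}
\eps_i\leq2N^2\eps\, r_{N-i}\qquad(2\leq i\leq n).
\end{equation}
By Theorem \ref{AI}(1) and \eqref{compare},
\begin{equation}\label{first}
\vol(X)=L^N\lesssim\eps_1\,\eps^n\,\Pi_n,\qquad\text{and hence}\qquad 1/\eps_1\lesssim\Pi_n .
\end{equation}
If $\eps_1\leq8N^2\eps\, r_{n-1}$, then $1/\eps\lesssim r_{n-1}\Pi_n\leq\Pi_n^2$, and we are done. From now on, assume that $\eps_1>8N^2\eps\, r_{n-1}$.

\medskip
\emph{Step 3.} The variety $W$.

By \eqref{minima}, $\eps_2<\eps_1/4$. So Step 1 applies with $i=1$ and $\delta=\eps_1/2$. We obtain a horizontal prime divisor $Z$ through a very general point, with $\eps(L|_Z)\leq\eps$. We also obtain an effective divisor $D\sim_\bQ L$ in which $Z$ has coefficient $\tau\geq\eps_1/2$.

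Let $W$ be the normalization of $Z$. Since $K_Y\sim0$, adjunction for $(Y,D/\tau)$ gives
\begin{equation}\label{KW}
K_W+\Theta_0\sim_\bQ\tau^{-1}L|_W,\qquad\Theta_0\geq0 .
\end{equation}
By \eqref{first}, we have $L^n\cdot Z\leq L^N/\tau\lesssim\eps^n\,\Pi_n$.

Put $c=\lfloor2N/\eps\rfloor+1$ and $A=cL|_W$. Then $A$ is effective and ample, and
$$A^n\lesssim\Pi_n .$$
Since $c>1/\tau$, condition (1) of Theorem \ref{key} follows from \eqref{KW}. By Lemma \ref{sesh}(2), the space $R_{\leq c}$ defines a map which is an embedding near a very general point of $Y$. Hence there are homogeneous elements $s_j\in R_{m_j}$, with $1\leq m_j\leq c$, whose restrictions
$$h_j=s_j|_W\in H^0(A),\qquad 1\leq j\leq n,$$
are algebraically independent. This is condition (2).

\medskip
\emph{Step 4.} The tautological form on $W$.

The rational map $W\dashrightarrow X$ is dominant and generically finite, and $Z\neq L$. So $\omega=\theta|_W$ is a nonzero rational $n$-form. By \eqref{taut}, for every $s\in R_m$ the form $s|_W\cdot\omega^m$ is the pullback of a pluricanonical form of $X$. It is therefore holomorphic on a resolution of $W$.

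We also have $\Div_W\omega\geq0$. Indeed, let $E\subset W$ be a prime divisor. Its image in $Y$ has dimension $n-1\geq1$, so it is not the vertex. Hence some $s\in R_m$ with $m\geq1$ has $\ord_E(s|_W)\leq0$. It follows that $m\ord_E\omega\geq0$.

\medskip
\emph{Step 5.} Conclusion.

Apply Theorem \ref{key} to each $h_j$. We get an integer $Q\lesssim\Pi_n\log\Pi_n$ such that
$$h_1,\dots,h_n\in H^0\bigl(Q(\Div_W\omega+\Theta_0)\bigr).$$
By \eqref{KW} and Lemma \ref{sesh}(1), we have $\eps\geq\eps(L|_W)\geq\tau/Q$. Together with \eqref{first}, this gives
$$1/\eps\leq2Q/\eps_1\lesssim\Pi_n^2\log\Pi_n .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{rec} and Corollary \ref{cor}]
Proposition \ref{general} implies $r_n\lesssim\Pi_n^3$. So $\log\Pi_{n+1}\leq4\log\Pi_n+O(n\log n)$, and hence
$$\log\Pi^+_n\leq\log\Pi_n=O(4^n).$$
The logarithmic factors in Propositions \ref{plus} and \ref{general} can therefore be absorbed into $n^{Cn}$. This proves Theorem \ref{rec}.

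That theorem gives
$$\log\Pi_{n+1}\leq3\log\Pi_n+Cn\log n,\qquad \log\Pi^+_{n+1}\leq2\log\Pi^+_n+Cn\log n .$$
Since $\sum 2^{-n}n\log n$ converges, the corollary follows.
\end{proof}

The last ingredient is the following lower bound.

\begin{thm}[Esser--Totaro--Wang \cite{ETW23}]\label{ETW}
For every sufficiently large $n$, there is a smooth projective $n$-fold of general type with $p_g>0$ and with volume less than $2^{-2^{n/2}}$.
\end{thm}

Since $r_s(X)^n\vol(X)\geq1$ for every $n$-fold $X$ of general type, it follows that
\begin{equation}\label{lower}
\log r_n\geq\log r_n^+\geq2^{n/2-o(n)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
For (1), put $\ell_n=\log r_n$, $\kappa=2.01$ and $\vartheta=1/10$. For (2), put $\ell_n=\log r_n^+$, $\kappa=1.01$ and $\vartheta=1/7$. Let $S_n=\ell_1+\dots+\ell_n$. By Theorem \ref{rec} and \eqref{lower}, there is $n_0\geq2$ such that
$$\ell_n\leq\kappa S_{n-1}\qquad(n\geq n_0).$$

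Call $n$ \emph{good} if $\ell_n>1.04\,\ell_{n-1}$. Divide $\{n_0,\dots,m\}$ into intervals, starting a new one at $n_0$ and at each good integer. Let $g$ be the number of intervals. If an interval starts at $n$ and has length $t$, then
$$S_{n+t-1}\leq S_{n-1}+t\,(1.04)^{t-1}\ell_n\leq(1.04)^t(1+\kappa t)\,S_{n-1}.$$
Multiply these inequalities and use the concavity of the logarithm. This gives
$$\frac1m\log S_m\leq\log1.04+\frac gm\log\Bigl(1+\kappa\frac mg\Bigr)+O(1/m).$$
By \eqref{lower}, the left side is at least $\frac12\log2-o(1)$.

The function $x\mapsto x\log(1+\kappa/x)$ is increasing. With natural logarithms, both choices of $(\kappa,\vartheta)$ satisfy
$$\log1.04+\vartheta\log(1+\kappa/\vartheta)<0.345<0.346<\tfrac12\log2 .$$
Hence $\liminf g/m>\vartheta$. There are at least $g-1$ good integers up to $m$, so (1) and (2) follow.

Finally, \eqref{lower} gives $r_{n-1}^{1.04}\geq nr_{n-1}+2$ for all large $n$. This proves the last assertion.
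\end{proof}

\end{document}
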